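\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\AZ}{{\mathcal A}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}

\numberwithin{equation}{section}

\begin{document}

\title[A diffusive lower bound for the self-avoiding walk]
{A diffusive lower bound for the self-avoiding walk in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mean-square end-to-end distance of the uniform $n$-step self-avoiding walk on $\Z^2$ is at least $c\,n$, for an absolute constant $c>0$. This is deduced from a maximal inequality of L\'evy type, which also shows that each moment of the end-to-end distance is comparable to the same moment of the diameter, uniformly in $n$. The same results hold on the triangular lattice.
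\end{abstract}

\maketitle

\section{Introduction}

The self-avoiding walk is the basic model of a linear polymer with excluded volume. The question of how far it travels has been studied since the work of Flory \cite{Flory}. In high dimensions the answer is known in great detail, but in low dimensions even very crude estimates have been difficult to prove. See \cite{MS} and \cite{BDGS} for general accounts. This paper deals with lower bounds in dimension two.

An $n$-step self-avoiding walk on $\Z^d$ is a sequence $\gamma=(\gamma_0,\ldots,\gamma_n)$ of distinct points of $\Z^d$ such that $\gamma_0=0$ and $|\gamma_{i}-\gamma_{i-1}|=1$ for $1\leq i\leq n$, where $|\cdot|$ is the Euclidean norm. We write $\WW_n$ for the set of these walks, $\PP_n$ for the uniform probability on $\WW_n$, and $\E_n$ for the corresponding expectation. The mean-square end-to-end distance $\E_n|\gamma_n|^2$ is expected to grow like $n^{2\nu+o(1)}$, for some exponent $\nu=\nu(d)$.

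For $d\geq5$, Hara and Slade \cite{HS} proved in 1992 that $\E_n|\gamma_n|^2$ is asymptotic to a constant times $n$. For $d=2$ the predicted exponent is $\nu=3/4$. This value was derived non-rigorously by Nienhuis \cite{Nienhuis}, and it agrees with the conjectural scaling limit identified by Lawler, Schramm, and Werner \cite{LSW}. On the honeycomb lattice there are special exact identities, such as the one of Duminil-Copin and Smirnov \cite{DS}. For that lattice, the recent preprint \cite{OpenAI} obtains the exponent $4/3=1/\nu$ for the mean length of critical chords of a hexagon. No identities of this kind are known for the uniform walk on $\Z^2$.

The simple random walk has mean-square displacement $n$, and one expects self-avoidance to push the endpoint further away. Nevertheless, proving that
\begin{equation}\label{eqconj}
\E_n|\gamma_n|^2\geq c\,n
\end{equation}
for $d=2,3,4$ is a long-standing problem, which is discussed in the opening sections of both \cite{MS} and \cite{BDGS}. In the plane the \emph{diameter} of the walk is at least of order $\sqrt n$, just by counting vertices. The difficulty is to rule out that the walk typically comes back close to its starting point. To my knowledge, the best published estimate is due to Madras \cite{Madras}, who showed that $\E_n|\gamma_n|^2\geq c\,n^{4/(3d)}$. For $d=2$ this gives $c\,n^{2/3}$. In a related direction, Duminil-Copin, Glazman, Hammond, and Manolescu \cite{DGHM} proved that $\sup_z\PP_n(\gamma_n=z)\to0$. As for upper bounds, Duminil-Copin and Hammond \cite{DH} showed that $\E_n|\gamma_n|^2=o(n^2)$ for all $d\geq2$.

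Our main result establishes \eqref{eqconj} for $d=2$.

\begin{theorem}\label{teo1}
For the uniform self-avoiding walk on $\Z^2$ and every $n\geq1$,
$$\PP_n\Big(|\gamma_n|\geq \frac{\sqrt n}{20}\Big)\geq\frac1{400}.$$
In particular, $\E_n|\gamma_n|^2\geq n/160000$.
\end{theorem}

Thus $\nu(2)\geq1/2$ if this exponent exists. No effort has been made to optimize the constants. Theorem \ref{teo1} follows from the next result, which compares the endpoint with the whole trajectory at every scale.

\begin{theorem}\label{teo2}
For the uniform self-avoiding walk on $\Z^2$, every $n\geq1$, and every $a>0$,
\begin{equation}\label{eqmax}
\PP_n\Big(\max_{0\leq i\leq n}|\gamma_i|\geq 7a\Big)\leq 400\,\PP_n\big(|\gamma_n|\geq a\big).
\end{equation}
Consequently, for all $p>0$,
\begin{equation}\label{eqmom}
\E_n|\gamma_n|^p\leq \E_n(\diam\gamma)^p\leq 400\cdot 14^p\;\E_n|\gamma_n|^p.
\end{equation}
\end{theorem}

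By \eqref{eqmom}, the end-to-end distance and the diameter define the same exponent $\nu$. Both theorems have counterparts on the triangular lattice (see Theorem \ref{teotri}).

For bridges we get an inequality with no loss in the constant. Write $\gamma_i=(x_i,y_i)$, and call $\gamma\in\WW_n$ a bridge if $x_0<x_i\leq x_n$ for $1\leq i\leq n$.

\begin{theorem}\label{teo3}
Let $\PP^{\rm br}_n$ be the uniform probability on the $n$-step bridges in $\Z^2$. If $a>0$ and $b<a$, then
$$\PP^{\rm br}_n\Big(\max_{0\leq i\leq n} y_i\geq a,\ y_n\leq b\Big)\leq \PP^{\rm br}_n\big(y_n\geq 2a-b\big).$$
In particular, $\PP^{\rm br}_n(\max_i y_i\geq a)\leq 2\,\PP^{\rm br}_n(y_n\geq a)$.
\end{theorem}

For the simple random walk and integers $a,b$, the first inequality is an equality, by the classical reflection argument.

Theorem \ref{teo1} is still far from the predicted order $n^{3/2}$. The methods below do not show that $\E_n|\gamma_n|^2/n\to\infty$, although by \eqref{eqmom} this is now equivalent to the same statement for the diameter. They also say nothing about $d=3,4$, since they depend on the Jordan curve theorem.

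The proofs start from the unfolding operation of Hammersley and Welsh \cite{HW}, versions of which are also used in \cite{Madras} and \cite{DGHM}. If the part of a walk that follows its highest point is reflected upwards, the result is self-avoiding and its endpoint is high. However, many walks may have the same image, because the reflection time cannot be read off from the result. To get around this, we allow each walk to be reflected at any time at which its height attains a running maximum, provided the result is self-avoiding. Then we use Hall's marriage theorem to choose these times so that all the images are different. Hall's condition follows from a topological lemma which says that, in a suitable position, two reflections that separately preserve self-avoidance also preserve it together.

\section{Preliminaries}

Until Section \ref{sectri} the lattice is $\Z^2$. The integer $n\geq1$ is fixed, and times are integers in $[0,n]$. The cardinality of a set $S$ is denoted by $\#S$.

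\subsection{Walks and directions}

We identify a nearest-neighbor walk with the polygonal curve that joins its consecutive vertices. The walk is self-avoiding if and only if this curve is simple. For $s\leq t$, we denote by $\gamma[s,t]$ the part of the curve between the times $s$ and $t$.

Consider the set of eight directions
$$U=\big\{(\cos \tfrac{k\pi}4,\,\sin \tfrac{k\pi}4):\,0\leq k\leq7\big\}.$$
For $u\in U$, we let $u^\perp\in U$ be its rotation by the angle $\pi/2$. If a line passes through a point of $\Z^2$ and is orthogonal to some $u\in U$, then the reflection in this line is an automorphism of the lattice.

\subsection{Reflections}

Given $u\in U$, we use the coordinates
$$x(z)=\ip{z}{u^\perp},\qquad y(z)=\ip zu,$$
and we write $x_i=x_i(\gamma)=x(\gamma_i)$ and $y_i=y_i(\gamma)=y(\gamma_i)$.

Let $\gamma$ be an $n$-step nearest-neighbor walk from the origin, not necessarily self-avoiding, and let $t$ be a time. We denote by $R_t\gamma=R^u_t\gamma$ the walk obtained by reflecting $\gamma[t,n]$ in the line $\{y=y_t\}$. That is,
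$$x_i(R_t\gamma)=x_i,\qquad
y_i(R_t\gamma)=\begin{cases} y_i&\text{if }i\leq t,\\ 2y_t-y_i&\text{if }i\geq t.\end{cases}$$
This is again a nearest-neighbor walk from the origin. The map $R_t$ just changes the signs of the increments $y_i-y_{i-1}$ with $i>t$. So, for a fixed $u$, the maps $R_0,\ldots,R_n$ are commuting involutions, and they do not change the sequence $(x_i)$.

The next observation goes back to \cite{HW}.

\begin{lemma}\label{lemtop}
If $\gamma\in\WW_n$ and $y_t=\max_i y_i$, then $R_t\gamma\in\WW_n$.
\end{lemma}

\begin{proof}
The curve $\gamma[0,t]$ lies in $\{y\leq y_t\}$, and the reflection of $\gamma[t,n]$ lies in $\{y\geq y_t\}$. A common point is fixed by the reflection, so it belongs to $\gamma[0,t]\cap\gamma[t,n]=\{\gamma_t\}$.
\end{proof}

\subsection{Matchings and plane topology}

We need Hall's theorem \cite{Hall} in the following form.

\begin{theorem}\label{teohall}
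Let $X,Y$ be finite sets, and let a set $N(\xi)\subset Y$ be given for each $\xi\in X$. For $S\subset X$, put $N(S)=\bigcup_{\xi\in S}N(\xi)$. If $\#N(S)\geq\#S$ for all $S\subset X$, then there is an injective map $\Phi:X\to Y$ such that $\Phi(\xi)\in N(\xi)$ for all $\xi\in X$.
\end{theorem}

Apart from this, we use only the Jordan curve theorem and one of its standard consequences: if two curves lie in a closed rectangle, and one joins the left and right sides while the other joins the top and bottom sides, then they intersect. This is trivially true also when the rectangle degenerates to a segment.

\subsection{The Main Lemma}\label{secmain}

All the theorems in the Introduction will be derived from the next result.

\begin{mlemma}\label{mainlemma}
Let $u\in U$, $a\in\R$, and $0\leq l<r\leq n$. Let $\AZ$ be the set of the walks $\gamma\in\WW_n$ that satisfy the following two conditions:
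\begin{itemize}
\item[(a)] $\{x_l,x_r\}=\{\min_i x_i,\,\max_i x_i\}$;
\item[(b)] $\max_i y_i\geq a$, and this maximum is attained at some time in $(l,r)$.
\end{itemize}
Then there is an injective map $\Phi:\AZ\to\WW_n$ such that, for each $\gamma\in\AZ$,
$$\Phi(\gamma)=R_t\gamma\quad\text{for some $t=t(\gamma)\in(l,r)$ with $y_t(\gamma)\geq a$.}$$
\end{mlemma}

We say that a time $t$ is \emph{admissible} for $\gamma\in\AZ$ if
\begin{equation}\label{eqadm}
l<t<r,\qquad y_t(\gamma)=\max_{i\leq t}y_i(\gamma)\geq a,\qquad\text{and}\qquad R_t\gamma\in\WW_n.
\end{equation}
We set
$$N(\gamma)=\{R_t\gamma:\ t\text{ is admissible for }\gamma\}.$$
By Theorem \ref{teohall}, the Main Lemma will be proved once we show that
\begin{equation}\label{eqhall}
\#N(S)\geq\#S\qquad\text{for all }S\subset\AZ.
\end{equation}
This is done in Section \ref{sec3}, where we also deduce Theorem \ref{teo3}. Theorems \ref{teo1} and \ref{teo2} are proved in Section \ref{sec4}.

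\section{The proof of the Main Lemma}\label{sec3}

In the first two subsections, $u,a,l,r$ are as in the Main Lemma.

\subsection{A topological lemma}

\begin{lemma}\label{lemsquare}
Let $\omega\in\WW_n$ satisfy the condition {\rm (a)} of the Main Lemma, and let $l<t<m<r$. Suppose that
\begin{equation}\label{eqrec}
y_i(\omega)\leq y_t(\omega)\ \text{ for all }i\leq t,\qquad y_i(\omega)\geq y_m(\omega)\ \text{ for all }i\geq m.
\end{equation}
If $R_t\omega$ and $R_m\omega$ are self-avoiding, then so is $R_tR_m\omega$.
\end{lemma}

\begin{proof}
In this proof $x_i,y_i$ are the coordinates of $\omega_i$. Changing the sign of $x$ if necessary, we may assume that $x_l=\min_i x_i$ and $x_r=\max_i x_i$. Put
$$P=\omega[0,t],\qquad M=\omega[t,m],\qquad F=\omega[m,n].$$
Let $P^*$ be the reflection of $P$ in $\{y=y_t\}$, and let $F^*$ be the reflection of $F$ in $\{y=y_m\}$. These five arcs lie in the strip $\Sigma=\{x_l\leq x\leq x_r\}$. By \eqref{eqrec},
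\begin{equation}\label{eqsides}
\begin{aligned}
P&\subset\{y\leq y_t\},&\qquad P^*&\subset\{y\geq y_t\},\\
F&\subset\{y\geq y_m\},&\qquad F^*&\subset\{y\leq y_m\}.
\end{aligned}
\end{equation}

The walk $R_m\omega$ is the concatenation of $P$, $M$, $F^*$. Up to a reflection of the whole plane, $R_t\omega$ is the concatenation of $P^*$, $M$, $F$, and $R_tR_m\omega$ is the concatenation of $P^*$, $M$, $F^*$. So the hypotheses give
\begin{equation}\label{eqdisj}
P^*\cap(M\cup F)=\{\omega_t\},\qquad F^*\cap(P\cup M)=\{\omega_m\},
\end{equation}
and we only have to show that $P^*\cap F^*=\varnothing$.

Suppose that there is a point $z\in P^*\cap F^*$. Since $\omega_t$ and $\omega_m$ are different points of $M$, \eqref{eqdisj} shows that $\omega_t\notin F^*$ and $\omega_m\notin P^*$. Hence $z\neq\omega_t$ and $z\neq\omega_m$. Using \eqref{eqdisj} again, we get
$$z\notin P\cup M\cup F.$$

Now we prolong $\omega[l,r]$ by two half-lines, setting
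$$\Gamma=\{x<x_l,\ y=y_l\}\ \cup\ \omega[l,r]\ \cup\ \{x>x_r,\ y=y_r\}.$$
The half-lines do not meet $\Sigma$. So $\Gamma\cup\{\infty\}$ is a Jordan curve in the sphere, and $z\notin\Gamma$. The set $\R^2\setminus\Gamma$ has two components. One of them, $\Omega^+$, contains all the points with $y$ large enough, and the other, $\Omega^-$, contains all the points with $-y$ large enough. In particular,
$$\{x<x_l,\ y>y_l\}\subset\Omega^+,\qquad \{x>x_r,\ y<y_r\}\subset\Omega^-.$$

We claim that $z\in\Omega^+$. Let $\omega_l^*\in P^*$ be the reflection of $\omega_l$, and let $A$ be the subarc of $P^*$ that joins $z$ to $\omega_l^*$ (it may be a single point). The point $\omega_t$ is an endpoint of $P^*$. It differs from $z$, and it differs from $\omega_l^*$ because $l<t$. Thus $\omega_t\notin A$, and by \eqref{eqdisj} the compact set $A$ is at positive distance from $M\cup F$.

It follows that, for all small $\ve>0$, the translate $A+\ve u$ does not meet $M\cup F$. It does not meet $P$ either, by \eqref{eqsides}, and it is contained in $\Sigma$. Therefore $A+\ve u$ is a connected subset of $\R^2\setminus\Gamma$. Its point $\omega_l^*+\ve u$ satisfies $x=x_l$ and $y>y_t\geq y_l$, so it lies in the closure of $\Omega^+$, and hence in $\Omega^+$. We deduce that $z+\ve u\in\Omega^+$ for all small $\ve>0$. Since $z\notin\Gamma$, the claim follows.

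Next we repeat this argument with $F^*$. Let $\omega_r^*\in F^*$ be the reflection of $\omega_r$, and let $B$ be the subarc of $F^*$ that joins $z$ to $\omega_r^*$. As $m<r$ and $z\neq\omega_m$, we have $\omega_m\notin B$. By \eqref{eqdisj} and \eqref{eqsides}, $B-\ve u$ is disjoint from $\Gamma$ for all small $\ve>0$. Its point $\omega_r^*-\ve u$ satisfies $x=x_r$ and $y<y_m\leq y_r$, so it belongs to $\Omega^-$. Hence $z\in\Omega^-$, which contradicts the claim.
\end{proof}

\subsection{Proof of \eqref{eqhall}}

For $\gamma\in\AZ$, let $m(\gamma)$ be the last time in $(l,r)$ at which $y_i(\gamma)$ equals its maximum over $0\leq i\leq n$. This time exists by (b), and it is admissible by Lemma \ref{lemtop}. Further,
\begin{equation}\label{eqlast}
t\leq m(\gamma)\qquad\text{for every time $t$ that is admissible for $\gamma$.}
\end{equation}
Indeed, an admissible time $t>m(\gamma)$ would satisfy $y_t\geq y_{m(\gamma)}$, against the choice of $m(\gamma)$.

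We prove \eqref{eqhall} by induction on $\#S$. The inductive step resembles the usual deduction of Tutte's criterion for perfect $2$-matchings \cite{Tutte} from Hall's theorem, where one removes from a set of vertices those that have a neighbor in the set.

The case $S=\varnothing$ is trivial. So let $S\neq\varnothing$, and put
$$m=\max_{\gamma\in S}m(\gamma).$$
Consider the set
$$D=\big\{\gamma\in S:\ R_m\gamma\in N(S),\ \text{ and }\ y_i(\gamma)\leq y_m(\gamma)\text{ for all }i\geq m\big\}.$$
It contains every $\gamma\in S$ with $m(\gamma)=m$, so it is not empty. We claim that
\begin{equation}\label{eqclaim}
N(S\setminus D)\cap R_m(D)=\varnothing.
\end{equation}
Let us first see that this is enough. Both $N(S\setminus D)$ and $R_m(D)$ are subsets of $N(S)$, and $R_m$ is injective. So \eqref{eqclaim} and the induction hypothesis give
$$\#N(S)\geq \#N(S\setminus D)+\#D\geq \#(S\setminus D)+\#D=\#S.$$

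To prove \eqref{eqclaim}, suppose that $\gamma\in D$, that $\gamma'\in S$, and that
$$\omega:=R_m\gamma=R_t\gamma'$$
for some time $t$ that is admissible for $\gamma'$. We have to show that $\gamma'\in D$. By \eqref{eqlast}, $t\leq m(\gamma')\leq m$. If $t=m$, then $\gamma'=\gamma$ and we are done. So we may assume that $l<t<m<r$.

Let us check the hypotheses of Lemma \ref{lemsquare}. The walk $\omega$ is self-avoiding because $t$ is admissible for $\gamma'$, and it satisfies (a) because the reflections preserve $(x_i)$. The three walks $\gamma$, $\gamma'$, $\omega$ coincide up to time $t$. Hence
\begin{equation}\label{eqthree}
y_t=\max_{i\leq t}y_i\geq a\qquad\text{for each of }\gamma,\ \gamma',\ \omega.
\end{equation}
Since $\gamma\in D$ and $\omega=R_m\gamma$, we also have
\begin{equation}\label{eqfut}
y_i(\omega)\geq y_m(\omega)\qquad\text{for all }i\geq m.
\end{equation}
Finally, $R_t\omega=\gamma'$ and $R_m\omega=\gamma$ are self-avoiding.

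By Lemma \ref{lemsquare}, the walk
$$R_t\gamma=R_tR_m\omega=R_mR_t\omega=R_m\gamma'$$
is self-avoiding. Together with \eqref{eqthree}, this says that $t$ is admissible for $\gamma$. Therefore
$$R_m\gamma'=R_t\gamma\in N(\gamma)\subset N(S).$$
Moreover, as $\gamma'=R_t\omega$ and $t<m$, \eqref{eqfut} gives $y_i(\gamma')\leq y_m(\gamma')$ for all $i\geq m$. So $\gamma'\in D$. This proves \eqref{eqclaim}, and with it \eqref{eqhall} and the Main Lemma. \qed

\subsection{The case of bridges}

\begin{proof}[Proof of Theorem \ref{teo3}]
We apply the Main Lemma with $u=(0,1)$, $l=0$, and $r=n$. Every bridge satisfies (a). Let $\gamma$ be a bridge with $\max_iy_i\geq a$ and $y_n\leq b$. Since $y_0=0<a$ and $y_n<a$, the maximum is attained in $(0,n)$, and so $\gamma\in\AZ$. The walk $\Phi(\gamma)=R_t\gamma$ is self-avoiding and has the same horizontal coordinates as $\gamma$. Hence it is a bridge, and its final height is
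$$2y_t(\gamma)-y_n(\gamma)\geq 2a-b.$$
As $\Phi$ is injective, the first inequality follows. For the second one, take for $b$ the largest integer smaller than $a$, and add $\PP_n^{\rm br}(y_n\geq a)$ to both sides.
\end{proof}

\section{The case of general walks}\label{sec4}

For a general walk, the highest point need not be visited between the leftmost and the rightmost points. We will compensate for this by choosing the direction $u$ according to the walk.

\subsection{Free directions}

For $\gamma\in\WW_n$ and $u\in U$, put
$$h_\gamma(u)=\max_{0\leq i\leq n}\ip{\gamma_i}u,$$
and let $\tau_u=\tau_u(\gamma)$ be the first time at which this maximum is attained. Notice that $h_\gamma(u)\geq0$, because $\gamma_0=0$. We denote by $I_u=I_u(\gamma)$ the closed interval with endpoints $\tau_u$ and $\tau_{-u}$, so that $I_u=I_{-u}$. We say that $u$ is \emph{free} for $\gamma$ if
$$\tau_u\in I_{u^\perp}.$$
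By a \emph{cross} we mean a set of the form $\{u,-u,u^\perp,-u^\perp\}$ with $u\in U$.

\begin{lemma}\label{lemfree}
For every $\gamma\in\WW_n$, each cross contains at least two free directions.
\end{lemma}

\begin{proof}
Write the cross as $\{v,-v,w,-w\}$, with the signs chosen so that $I_v=[\tau_v,\tau_{-v}]$ and $I_w=[\tau_w,\tau_{-w}]$. Let $Q$ be the smallest closed rectangle with sides parallel to $v$ and $w$ that contains $\gamma$. The arc $\gamma[\tau_v,\tau_{-v}]$ joins two opposite sides of $Q$, and $\gamma[\tau_w,\tau_{-w}]$ joins the other two. So these arcs intersect. Since $\gamma$ is simple, it follows that $I_v\cap I_w\neq\varnothing$.

Thus $\max(\tau_v,\tau_w)$ belongs to both intervals, so $v$ or $w$ is free. Likewise, $\min(\tau_{-v},\tau_{-w})$ belongs to both intervals, so $-v$ or $-w$ is free.
\end{proof}

For $u\in U$ and $a\geq0$, we set
$$\FF(u,a)=\{\gamma\in\WW_n:\ u\text{ is free for }\gamma\text{ and }h_\gamma(u)\geq a\},\qquad \FF(a)=\bigcup_{u\in U}\FF(u,a).$$
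From Lemma \ref{lemfree} we obtain the following criterion, valid for all $\gamma\in\WW_n$:
\begin{equation}\label{eqcrit}
\text{if $h_\gamma\geq a$ at three directions of one cross, then $\gamma\in\FF(a)$.}
\end{equation}

\begin{lemma}\label{lemmap}
For $u\in U$ and $a\geq0$, there is a map $\Phi_{u,a}:\FF(u,a)\to\WW_n$ which is at most three-to-one and such that, for each $\gamma\in\FF(u,a)$,
$$\Phi_{u,a}(\gamma)=R_t^u\gamma\quad\text{for some $t\in I_{u^\perp}(\gamma)$ with $\ip{\gamma_t}u\geq a$.}$$
\end{lemma}

\begin{proof}
The maps $R_t^u$ do not change the interval $I_{u^\perp}$. So it is enough to construct the map on the walks of $\FF(u,a)$ for which $I_{u^\perp}$ is a given interval $[l,r]$. We split these walks into three classes. If $\tau_u=l$, we apply $R_l^u$. If $\tau_u=r>l$, we apply $R^u_r$. These two maps are injective, and their values are self-avoiding by Lemma \ref{lemtop}. The remaining walks satisfy $l<\tau_u<r$. They belong to the set $\AZ$ of the Main Lemma, and to them we apply the injective map $\Phi$.
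\end{proof}

\begin{lemma}\label{lemF}
For all $a>0$,
$$\PP_n(\FF(a))\leq 16\,\PP_n(|\gamma_n|\geq a).$$
\end{lemma}

\begin{proof}
If $\gamma\in\FF(u,a)$ and $\ip{\gamma_n}u<a$, then the walk $\gamma'=\Phi_{u,a}(\gamma)=R_t^u\gamma$ satisfies
$$\ip{\gamma'_n}u=2\ip{\gamma_t}u-\ip{\gamma_n}u>a.$$
By Lemma \ref{lemmap}, such walks $\gamma$ have total probability at most $3\,\PP_n(\ip{\gamma_n}u\geq a)$. Hence
$$\PP_n(\FF(u,a))\leq 4\,\PP_n(\ip{\gamma_n}u\geq a).$$
Now we sum over $u\in U$. The inequality $\ip{\gamma_n}u\geq a$ forces $|\gamma_n|\geq a$. For a given walk it holds for at most four directions, since it cannot hold for both $u$ and $-u$. The lemma follows.
\end{proof}

\subsection{Walks with no distant free direction}

A large walk may fail to be in $\FF(a)$. This can happen when it starts near a corner of its bounding rectangle. The next lemma shows that one preliminary reflection takes care of this case.

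\begin{lemma}\label{lemcorner}
Let $a>0$, and let $\gamma\in\WW_n\setminus\FF(a)$ satisfy $\max_i|\gamma_i|\geq7a$. Then there is some $u\in U$ such that $\gamma\in\FF(u,0)$ and $\Phi_{u,0}(\gamma)\in\FF(a)$.
\end{lemma}

\begin{proof}
Let $z$ be a vertex of $\gamma$ with $|z|\geq 7a$. Choose orthogonal vectors $e_1,e_2\in U$ such that the angle between $z$ and $-(e_1+e_2)$ is at most $\pi/8$. Then
\begin{equation}\label{eqz}
\ip z{-e_j}\geq 7a\sin\frac\pi8>\frac52\,a\qquad\text{for }j=1,2.
\end{equation}
Since $\gamma\notin\FF(a)$, neither $-e_1$ nor $-e_2$ is free. By Lemma \ref{lemfree}, both $e_1$ and $e_2$ are free, and so $\gamma\in\FF(e_1,0)\cap\FF(e_2,0)$.

Put $s_1=\tau_{-e_1}$ and $s_2=\tau_{-e_2}$. We have $s_1\in I_{e_1}\setminus I_{e_2}$ and $s_2\in I_{e_2}\setminus I_{e_1}$. Interchanging $e_1$ and $e_2$ if necessary, we may assume that $s_1<s_2$. Then $I_{e_2}$ lies to the right of $s_1$, and $I_{e_1}$ lies to the left of $s_2$. As $e_1$ and $e_2$ are free, the times $\tau_{e_1}$ and $\tau_{e_2}$ belong to both intervals, and hence to $(s_1,s_2)$. Consequently,
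$$I_{e_1}\cup I_{e_2}\subset[s_1,s_2].$$

Let $p=\gamma_{s_1}$ and $q=\gamma_{s_2}$, and write $p=(p_1,p_2)$ and $q=(q_1,q_2)$ in the basis $e_1,e_2$. By \eqref{eqz},
$$p_1<-\tfrac52\,a,\qquad q_2<-\tfrac52\,a.$$
For $j=1,2$, the walk $\Phi_{e_j,0}(\gamma)$ is obtained by a reflection at a time $t\in[s_1,s_2]$ with $\ip{\gamma_t}{e_j}\geq0$. So it still passes through $p$. It also passes through the reflection of $q$, whose $j$-th coordinate is at least $-q_j$ and whose other coordinate is the same as that of $q$. We distinguish three cases.

\smallskip
\emph{Case 1: $p_2\leq-a$.} Let $\gamma'=\Phi_{e_2,0}(\gamma)$. The point $p$ shows that $h_{\gamma'}(-e_1)\geq a$ and $h_{\gamma'}(-e_2)\geq a$. The reflection of $q$ shows that $h_{\gamma'}(e_2)\geq a$. By \eqref{eqcrit}, $\gamma'\in\FF(a)$.

\smallskip
\emph{Case 2: $q_1\leq-a$.} Let $\gamma'=\Phi_{e_1,0}(\gamma)$. The point $p$ shows that $h_{\gamma'}(-e_1)\geq a$. The reflection of $q$ shows that $h_{\gamma'}(e_1)\geq a$ and $h_{\gamma'}(-e_2)\geq a$. Again $\gamma'\in\FF(a)$.

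\smallskip
\emph{Case 3: $p_2>-a$ and $q_1>-a$.} Consider the orthogonal directions
$$v=\frac{e_2-e_1}{\sqrt2}\in U,\qquad w=-\frac{e_1+e_2}{\sqrt2}\in U.$$
We have
$$\ip pv>\frac{3a}{2\sqrt2}>a,\qquad \ip q{-v}>\frac{3a}{2\sqrt2}>a,\qquad \ip zw>a.$$
By \eqref{eqcrit}, $\gamma\in\FF(a)$, contrary to our assumption. So this case does not occur.
\end{proof}

\subsection{Proof of Theorems \ref{teo1} and \ref{teo2}}

There are eight maps $\Phi_{u,0}$, and each of them is at most three-to-one. So Lemmas \ref{lemcorner} and \ref{lemF} give
$$\PP_n\Big(\max_i|\gamma_i|\geq7a\Big)\leq(1+8\cdot3)\,\PP_n(\FF(a))\leq 400\,\PP_n(|\gamma_n|\geq a),$$
which is \eqref{eqmax}. To get \eqref{eqmom}, multiply by $p\,a^{p-1}$, integrate over $a>0$, and use that
$$|\gamma_n|\leq\diam\gamma\leq2\max_i|\gamma_i|.$$
This proves Theorem \ref{teo2}.

Now let $\gamma\in\WW_n$ and $\rho=\max_i|\gamma_i|\geq1$. The open discs of radius $1/2$ centered at the $n+1$ vertices of $\gamma$ are disjoint, and they are contained in a disc of radius $\rho+1/2$. Comparing areas, we get $n+1\leq(2\rho+1)^2$, and so $n\leq 8\rho^2$. Thus every walk satisfies
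$$\rho\geq\sqrt{n/8}\geq\frac7{20}\,\sqrt n.$$
Theorem \ref{teo1} follows by taking $a=\sqrt n/20$ in \eqref{eqmax}. \qed

\section{Extension to the triangular lattice}\label{sectri}

In this last section $\WW_n$, $\PP_n$, and $\E_n$ refer to the $n$-step self-avoiding walks from the origin on the triangular lattice, which is generated by $(1,0)$ and $(\frac12,\frac{\sqrt3}2)$ and has edges of length one.

\begin{theorem}\label{teotri}
For the uniform self-avoiding walk on the triangular lattice, every $n\geq1$, and every $a>0$,
$$\PP_n\Big(\max_{0\leq i\leq n}|\gamma_i|\geq 8a\Big)\leq 888\,\PP_n\big(|\gamma_n|\geq a\big).$$
In particular, $\E_n|\gamma_n|^2\geq c\,n$ for an absolute constant $c>0$.
\end{theorem}

\begin{proof}
We now take
$$U=\big\{(\cos \tfrac{k\pi}6,\,\sin \tfrac{k\pi}6):\,0\leq k\leq11\big\}.$$
This set is invariant under $u\mapsto u^\perp$. The reflection in any line that passes through a vertex and is orthogonal to some $u\in U$ preserves the lattice. Also, a walk is self-avoiding if and only if its polygonal curve is simple. These are the only properties of the lattice that enter the proofs of the Main Lemma and of Lemmas \ref{lemfree} and \ref{lemmap}, so these results and \eqref{eqcrit} remain valid. In Lemma \ref{lemF}, the inequality $\ip{\gamma_n}u\geq a$ now holds for at most six directions, and the constant $16$ becomes $24$.

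Let us check that Lemma \ref{lemcorner} holds with $8a$ in place of $7a$. Given a vertex $z$ with $|z|\geq8a$, we can choose orthogonal vectors $e_1,e_2\in U$ such that the angle between $z$ and $-(e_1+e_2)$ is at most $\pi/12$. Then \eqref{eqz} is replaced by $\ip z{-e_j}\geq4a$ for $j=1,2$, and so $p_1\leq-4a$ and $q_2\leq-4a$. Cases 1 and 2 need no change. In Case 3 we use the orthogonal directions
$$v=\frac{e_2-\sqrt3\,e_1}2\in U,\qquad w=-\frac{e_1+\sqrt3\,e_2}2\in U.$$
Since $p_2>-a$ and $q_1>-a$, we have
$$\ip pv>\frac{4\sqrt3-1}2\,a>a,\qquad \ip q{-v}>\frac{4-\sqrt3}2\,a>a,\qquad\ip zw>a,$$
and \eqref{eqcrit} leads to the same contradiction as before.

As there are twelve maps $\Phi_{u,0}$, we obtain the maximal inequality with the constant $(1+12\cdot3)\cdot24=888$. Distinct vertices are still at distance at least one, so every walk satisfies $\max_i|\gamma_i|\geq\sqrt{n/8}$. Taking $8a=\sqrt{n/8}$ gives the last assertion.
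\end{proof}

\end{document}
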